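\documentclass[12pt]{article}

\usepackage{amssymb, amsfonts, amsmath, amsthm}
\usepackage[margin = 1in]{geometry}
\usepackage{url}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ps}{\{\!\{t\}\!\}}
\newcommand{\reg}{\mathrm{reg}}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\sTrop}{sTrop}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Remark}[Thm]{Remark}

\title{Characterizing real and positive tropical varieties\\ using balancing modulo two}
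\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent The realization problem asks which weighted fans are tropicalizations of algebraic
varieties. We solve its real version in every dimension and codimension.
Real tropical varieties carry natural multiplicities, these are balanced modulo two,
and every system of multiplicities that is balanced modulo two comes from an irreducible real variety.
In particular, the weights of positive tropical varieties are exactly the cycles modulo two,
and a matroid is orientable if and only if its Bergman fan is realized by a real variety with real multiplicity one.
The proofs rely on resolution of singularities, unoriented bordism, and algebraic approximation.
\end{abstract}

\section*{Introduction}

The tropicalization of an irreducible complex variety is a pure rational fan whose cones carry
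multiplicities satisfying a balancing condition \cite[Ch.~3]{MS}. Deciding which balanced fans arise in this way
is one of the basic problems of tropical geometry. Balancing suffices for curves and for hypersurfaces, see \cite{GSW},
but no simple answer is possible in general. For the Bergman fan of a matroid with weight one, the problem is
equivalent to representing the matroid over $\C$ \cite{KP}.

Much less is known about the structure of real tropical varieties. They are rational fans \cite{Ale}, and they
satisfy a fundamental theorem \cite{JSY,BaT}, but they cannot be read off from initial ideals \cite{Vin}.
Brake, Hauenstein, and Vinzant \cite{BHV}, who gave an algorithm for real tropical curves, point out that purity and
the usual balancing both fail over $\R$, and they leave open what a real multiplicity should be.
On the combinatorial side, Rau, Renaudineau, and Shaw \cite{RRS} introduced real phase structures on fans,
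extending the signed tropical curves of \cite{Mik}, and showed that on a Bergman fan they are
the orientations of the matroid. Such structures also exist on fans that are not tropicalizations of complex varieties.

In this paper, we prove a structure theorem for real tropical varieties together with its converse.
We define the multiplicity of a top-dimensional cone in an orthant by counting real branches.
These multiplicities have an even sum around each cone of codimension one. Our main result,
Theorem~\ref{thm:main}, is that \emph{this parity condition is the only constraint}: any multiplicities
satisfying it come from an irreducible real variety. The cones of lower dimension can be prescribed at
the same time. For a $k$-dimensional variety in $n$-space, this last statement holds for the full
real tropical variety when $n>2k$, and for the tropicalization of the nonsingular real points in all cases.
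It follows that every real phase structure is algebraic, and that every oriented matroid has a tropical
representation by a real variety. For example, the Bergman fan of the V\'amos matroid is the real tropical
variety of a threefold.

The parity condition is a tropical form of the fundamental class of Borel and Haefliger \cite{BH}, and for weight one it is
the even covering condition of \cite{RRS}. The converse uses the bordism theory of Thom \cite{Thom} and Conner and Floyd \cite{CF},
and the approximation method of Nash and Tognoli as developed in \cite{Tog,BT,AK}.
We know of no earlier application of these tools to the real realization problem.

Section~\ref{sec:background} defines real multiplicities and states the main theorem.
Balancing is proved in Section~\ref{sec:balancing} and its converse in Section~\ref{sec:realization}.
Section~\ref{sec:variants} treats positive tropical varieties, fans without weights, and non-constant coefficients.
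Section~\ref{sec:examples} gives examples from matroids.

\section{Background on real tropical geometry}\label{sec:background}

Let $K=\R\ps$ be the real closed field of Puiseux series, with valuation $\val:K^*\to\Q$. We write signs
additively, so that $\sgn(y)\in\F$ is $0$ for $y>0$ and $1$ for $y<0$. Both maps are applied to vectors coordinate-wise.
We use $\val$ rather than $-\val$; inverting all coordinates exchanges the two conventions.

\begin{Def}
The {\bf signed tropicalization} of a semialgebraic set $S\subset(\R^*)^n$ is
\[
\sTrop(S)\;=\;\overline{\{(\val(y),\sgn(y))~|~y\in S(K)\}}\;\subset\;\R^n\times\F^n .
\]
Its projection to $\R^n$ is denoted $\Trop_\R(S)$, and its part with sign $0$ is denoted $\Trop_+(S)$.
A {\bf signed fan} is a finite union of signed cones $\sigma\times\{s\}$, where $\sigma$ is a rational polyhedral cone and $s\in\F^n$.
\end{Def}

\begin{Thm}[\cite{Ale}, see also \cite{JSY}]\label{thm:Ale}
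The set $\sTrop(S)$ is a signed fan of dimension at most $\dim S$.
\end{Thm}

Since $\val$ and $\sgn$ are locally constant on $K^*$, replacing $S$ by its closure in $(\R^*)^n$ does not change $\sTrop(S)$.

Throughout, $1\le k<n$, and $T$ is the torus over $\R$ with coordinates $x_1,\dots,x_n$.
A {\bf real variety} is a reduced and irreducible closed subscheme $X\subset T$ over $\R$, of dimension $k$ unless stated otherwise.
Its function field is $\R(X)$, and $X_\reg(\R)$ is its set of nonsingular real points.
The real and positive tropical varieties of \cite{BHV} are $\Trop_\R(X(\R))$ and $\Trop_+(X(\R))$.

Multiplicities are easiest to define at generic points of cones. The {\bf rank} of $w\in\R^n$ is the dimension of the
$\Q$-span of its coordinates. It is also the dimension of the smallest rational subspace $L(w)\subset\R^n$ containing $w$.
We write $N(w)\subset\F^n$ for the reduction of $L(w)\cap\Z^n$ modulo two.
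Almost every point $w$ of a $j$-dimensional rational cone $\sigma$ has rank $j$, and we set $N(\sigma)=N(w)$ for such $w$.

\begin{Def}\label{def:mult}
Let $w$ have rank $k$. A {\bf real branch} of $X$ at $w$ is a valuation $\nu:\R(X)^*\to\R$ that is trivial on $\R^*$,
has residue field $\R$, and satisfies $\nu(x_i)=w_i$ for all $i$.
Its {\bf index} $e(\nu)$ is the index of $\Z w_1+\dots+\Z w_n$ in its value group.
Its {\bf phase} is the set of $s\in\F^n$ such that the residue of $x^a$ has sign $a\cdot s$ for all $a\in\Z^n$ with $a\cdot w=0$.
This is a coset of $N(w)$. The {\bf real multiplicity} of $X$ at $(w,s)$ is
\[
m_X(w,s)\;=\;\sum_\nu e(\nu),
\]
where $\nu$ runs over the real branches at $w$ whose phase contains $s$.
The {\bf number of sheets} $h_X(w,s)$ is the number of pairs consisting of a real branch at $w$ and a compatible ordering
of $\R(X)$ in which $\sgn(x)=s$.
\end{Def}

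Both numbers are finite by Proposition~\ref{prop:model} below.
For a curve, a real branch is a real point at infinity of the normalization, and its index is the lattice length of the vector of orders of
the $x_i$. Thus $m_X$ records the part of the usual multiplicity that comes from real branches, compare \cite[\S5.1]{BHV}.
The number $h_X$ counts Puiseux series solutions, see Proposition~\ref{prop:count}.

\begin{Def}\label{def:weight}
A {\bf real weight} of dimension $k$ on a rational fan $\Phi$ assigns an integer $m(\sigma,s)\ge0$ to each $k$-dimensional cone $\sigma\in\Phi$
and each $s\in\F^n$, depending only on $\sigma$ and the coset $s+N(\sigma)$. It is {\bf balanced modulo two} if
\begin{equation}\label{eq:balance}
\sum_{\sigma\supset\tau} m(\sigma,s)\;\equiv\;0 \pmod 2
\end{equation}
for every $(k-1)$-dimensional cone $\tau\in\Phi$ and every $s\in\F^n$.
Its {\bf support} $|m|$ is the union of the signed cones $\sigma\times\{s\}$ with $m(\sigma,s)>0$.
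\end{Def}

We identify $m$ with the function $m(w,s)$ on points of rank $k$ that equals $m(\sigma,s)$ on each $k$-dimensional cone $\sigma$ and vanishes elsewhere.
Subdividing or enlarging $\Phi$ affects neither this function nor condition \eqref{eq:balance}.

\begin{Example}
The sextic $x^6-x^3+y^2=0$ from \cite{BHV} has two real branches, $(t^2,\,t^3+\cdots)$ and $(1+\cdots,\,t)$, along the rays $(2,3)$ and $(0,1)$.
Each has index one and phase $\{(0,0),(0,1)\}$. The two rays are not balanced in the usual sense, but each sum in \eqref{eq:balance} is $0$ or $2$.
\end{Example}

We can now state the main result. A set of negative dimension is understood to be empty.

\begin{Thm}\label{thm:main}
Let $1\le k<n$.
\begin{enumerate}
\item[(a)] For every real variety $X\subset T$, the function $m_X$ is a real weight that is balanced modulo two.
\item[(b)] Let $m$ be a real weight of dimension $k$ that is balanced modulo two. Let $\Sigma$ be any nonempty signed fan
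obtained from $|m|$ by adding finitely many signed cones of dimension less than $k$.
Then there is a geometrically irreducible real variety $X\subset T$ with
\[
m_X\;=\;h_X\;=\;m \qquad\text{and}\qquad \sTrop(X_\reg(\R))\;=\;\Sigma,
\]
whose singular real points form a set of dimension at most $2k-n$.
\end{enumerate}
In particular, in {\rm (b)} the set $\sTrop(X(\R))$ is the union of $\Sigma$ and a signed fan of dimension at most $2k-n<k$.
It equals $\Sigma$ when $n>2k$.
\end{Thm}

\begin{Remark}
Nothing is asserted about the complex tropical variety of $X$, which is in general larger than the real one.
The branches that are not real are what restores balancing over $\Z$.
\end{Remark}

\section{Normal crossings and balancing}\label{sec:balancing}

\subsection{Models}

Both parts of Theorem~\ref{thm:main} pass through the same topological object, which imitates the real points of a
normal crossing compactification.

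\begin{Def}\label{def:model}
A {\bf model} consists of a closed smooth $k$-manifold $M$, not necessarily connected, and
\begin{enumerate}
\item finitely many real line bundles $\ell_j$ on $M$ with smooth sections $z_j$, such that at each $p\in M$
the sections indexed by $J(p)=\{j~|~z_j(p)=0\}$ have independent differentials;
\item a vector $v_j=(v_{j1},\dots,v_{jn})\in\Z^n$ for each $j$; and
\item a nowhere vanishing smooth section $u_i$ of $\bigotimes_j\ell_j^{-v_{ji}}$ for each $i=1,\dots,n$.
\end{enumerate}
The model is {\bf simplicial} if the vectors $v_j$ with $j\in J(p)$ are linearly independent for every~$p$.
\end{Def}

Let $D$ be the union of the zero sets of the $z_j$. A model defines a map
\begin{equation}\label{eq:xi}
\xi:M\setminus D\to(\R^*)^n,\qquad \xi_i\;=\;u_i\prod_j z_j^{v_{ji}} .
\end{equation}
Near a point $p$, the set $M\setminus D$ consists of $2^{|J(p)|}$ local orthants, and $\sgn(\xi)$ is constant on each.
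These signs form a coset $c_p\subset\F^n$ of the span of the $v_j$ with $j\in J(p)$, taken modulo two. We put
\[
\sigma_p=\cone(v_j~|~j\in J(p)) \qquad\text{and}\qquad |M|=\bigcup_{p\in M}\sigma_p\times c_p .
\]
A {\bf corner} is one of the finitely many points $p$ with $|J(p)|=k$, together with a local orthant at~$p$.

Suppose that $w\in\sigma_p$ has rank $k$. Then $|J(p)|=k$, and the $v_j$ with $j\in J(p)$ are a basis of a sublattice of finite index $e_p$ in $L(w)\cap\Z^n$.
We define $m_M(w,s)$ as the sum of $e_p$ over all $p$ with $w\in\sigma_p$ and $s\in c_p+N(w)$.
We define $h_M(w,s)$ as the number of corners of sign $s$ with $w\in\sigma_p$.
If $e_p$ is odd, then the $v_j$ reduce to a basis of $N(w)$, so each $s\in c_p+N(w)$ is the sign of exactly one corner at $p$.
If $e_p$ is even, they are dependent modulo two, so each $s$ is the sign of an even number of corners at $p$. Hence
\begin{equation}\label{eq:parity}
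m_M\equiv h_M \pmod 2, \qquad\text{and}\qquad m_M=h_M\ \text{ if all $e_p$ equal $1$.}
\end{equation}

A model is {\bf algebraic} if $M=Z(\R)$ for a smooth irreducible projective $k$-fold $Z$ over $\R$, the $\ell_j$ come from algebraic line bundles on $Z$,
and the $z_j$ and $u_i$ are rational sections that are regular at all real points. Then $\xi$ is a rational map $Z\dashrightarrow T$.
If it is birational onto $X$, we speak of an {\bf algebraic model of $X$}.

\begin{Prop}\label{prop:model}
If $M$ is an algebraic model of $X$, then $\sTrop(X_\reg(\R))=|M|$, $m_X=m_M$, and $h_X=h_M$.
\end{Prop}

\begin{proof}
We trivialize the line bundles near each real point $p$. Then $x_i$ is a unit times $\prod_{j\in J(p)}z_j^{v_{ji}}$ in the local ring at $p$,
and these $z_j$ are part of a regular system of parameters.

On a smooth irreducible variety, the real points of a nonempty Zariski open set are dense among all real points. Since $\xi$ is birational,
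$X_\reg(\R)$ and $\xi(M\setminus D)$ therefore have the same closure in $(\R^*)^n$. A $K$-point of $M\setminus D$ specializes to some $p\in M$.
Its image has valuation $\sum_{j\in J(p)}\val(z_j)v_j\in\sigma_p$ and sign in $c_p$.
By the implicit function theorem, the $z_j$ with $j\in J(p)$ take arbitrary nonzero values of positive valuation at such $K$-points. This proves the first equality.

Let $\nu$ be a real branch at $w$. Its center on $Z$ has residue field $\R$, so it is a real point $p$, and
$w=\sum_{j\in J(p)}\omega_jv_j$ with $\omega_j=\nu(z_j)>0$. As $w$ has rank $k$, there are exactly $k$ numbers $\omega_j$, they are
determined by $w$ and $p$, and they are independent over $\Q$. Distinct monomials in the $z_j$ thus have distinct values.
It follows that, for $f$ regular at $p$, the value $\nu(f)$ is the least value of a monomial in the Taylor series of $f$.
Conversely, this rule defines a real branch at $w$ whenever $w\in\sigma_p$. So real branches at $w$ correspond bijectively to points $p$ with $w\in\sigma_p$.

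The value group of $\nu$ has basis $(\omega_j)$. Hence $e(\nu)$ and $e_p$ both equal the greatest common divisor of the maximal minors of $(v_{ji})_{j\in J(p)}$.
If $a\in\Z^n$ and $a\cdot w=0$, then $x^a$ is a unit at $p$ whose sign is $a\cdot s$ for every $s\in c_p$. So the phase of $\nu$ is $c_p+N(w)$, and $m_X=m_M$.
By the Baer--Krull theorem \cite[\S10.1]{BCR}, the orderings compatible with $\nu$ correspond bijectively to the choices of signs of the $z_j$,
that is, to the corners at $p$. This gives $h_X=h_M$.
\end{proof}

\begin{Lemma}\label{lem:resolution}
Every real variety $X$ has an algebraic model such that, for each $p$, no nontrivial nonnegative combination of the $v_j$ with $j\in J(p)$ is zero.
\end{Lemma}

\begin{proof}
By Hironaka's theorem, the closure of $X$ in $(\P^1)^n$ has a projective resolution $Z$ over $\R$ on which the preimage of $(\P^1)^n\setminus T$
is a normal crossing divisor with smooth components $D_j$. Let $z_j$ be the canonical section of $\mathcal O(D_j)$, let $v_{ji}$ be the order of $x_i$ along $D_j$,
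and define $u_i$ by \eqref{eq:xi} with $\xi=x$. Each $v_j$ is nonzero. At any $p$, one of $x_i$ and $1/x_i$ is regular for each $i$.
So the $v_j$ with $j\in J(p)$ lie in a common closed orthant.
\end{proof}

\subsection{The balancing condition}

Fix a model as in Lemma~\ref{lem:resolution}, and a rational fan $\Phi$ such that each of the finitely many cones $\sigma_p$ is a union of cones of $\Phi$.
By Proposition~\ref{prop:model}, $m_X$ is a real weight on $\Phi$, and $h_X(\cdot,s)$ has a constant value $h_X(\sigma,s)$ on each $k$-dimensional cone $\sigma$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By \eqref{eq:parity}, it suffices to prove \eqref{eq:balance} for $h_X$. Fix $\tau$ and $s$, and choose $w\in\tau$ of rank $k-1$.
For a point $p$ with $|J(p)|=k$, let $d(p)$ be the number of $k$-dimensional cones $\sigma\in\Phi$ with $\tau\subset\sigma\subset\sigma_p$.
Let $b(p)$ be the number of $(k-1)$-element subsets $\beta\subset J(p)$ with $w\in\cone(v_j~|~j\in\beta)$.

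We claim that $d(p)\equiv b(p)$ modulo two. Both are zero if $w\notin\sigma_p$, so assume $w\in\sigma_p$.
Because of the rank of $w$, an expression $w=\sum_{j\in J(p)}\omega_jv_j$ has at most one zero coefficient.
If the $v_j$ are independent, then $(d(p),b(p))$ is $(2,0)$ when $w$ is in the relative interior of $\sigma_p$, and $(1,1)$ otherwise.
If they are dependent, then $d(p)=0$ and they span a space of dimension $k-1$. The solutions $\omega\in\R^{J(p)}$ then form a line.
This line lies in no coordinate hyperplane, since $w$ is not in the span of $k-1$ dependent integer vectors.
By Lemma~\ref{lem:resolution} it meets the nonnegative orthant in a compact set. This set is not a single point, since the line crosses the coordinate hyperplanes
transversely and one at a time. So it is a segment with endpoints on two different facets, and $b(p)=2$. This proves the claim.

Summing over the corners of sign $s$ gives
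\[
\sum_{\sigma\supset\tau}h_X(\sigma,s)\;\equiv\;\sum_{\beta}\#\{\text{corners of sign $s$ with }\beta\subset J(p)\} \pmod 2,
\]
where $\beta$ runs over the $(k-1)$-element sets of indices with $w\in\cone(v_j~|~j\in\beta)$.
For each $\beta$, the common zero set $C\subset M$ of the $z_j$ with $j\in\beta$ is a closed $1$-manifold.
Choosing a side of each of these $k-1$ hypersurfaces defines a finite covering $\widehat C\to C$.
Remove from $\widehat C$ the finitely many points at which another $z_j$ vanishes. Each remaining component has a sign, that of $\xi$ on the adjacent local orthants.
The corners being counted correspond bijectively to the ends of the open arcs of sign $s$. Each arc has two ends, so every term on the right is even.
\end{proof}

The number of sheets can be computed on a curve, as in \cite{BHV}. The next proposition makes this precise.

\begin{Prop}\label{prop:count}
Let $\sigma\in\Phi$ have dimension $k$, and let $I$ be a set of $k$ coordinates such that the projection $\R^n\to\R^I$ is injective on the span of $\sigma$.
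For every rational $w\in\sigma$ outside finitely many cones of dimension less than $k$,
\[
h_X(\sigma,s)\;=\;\#\{y\in X(K)~|~\val(y)=w,\ \sgn(y)=s,\ |y_i|=t^{w_i}\text{ for }i\in I\}.
\]
\end{Prop}

\begin{proof}
Over a dense Zariski open subset of $X$, the resolution is an isomorphism. We discard the boundary of $\sigma$ and the real tropicalization of the complement of this subset,
which has dimension less than $k$ by Theorem~\ref{thm:Ale}. The points $y$ then correspond to $K$-points of $M\setminus D$ specializing to points $p$ with $\sigma\subset\sigma_p$.
At such a point $p$, the matrix $(v_{ji})_{j\in J(p),\,i\in I}$ is invertible. After multiplying the $z_j$ by rational powers of positive units,
we have $|x_i|=\prod_j|z_j|^{v_{ji}}$ for $i\in I$. Write $w=\sum\omega_jv_j$ with $\omega_j>0$. The equations become $|z_j|=t^{\omega_j}$,
and they have exactly one solution in each local orthant.
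\end{proof}

\section{Realization}\label{sec:realization}

Given $m$ and $\Sigma$ as in Theorem~\ref{thm:main}(b), we construct $X$ in three steps.
\begin{enumerate}
\item Take $m(\sigma,s)$ copies of a cube for each cone $\sigma$ and each coset $s+N(\sigma)$.
Use \eqref{eq:balance} to close these cubes up to a model (Section~\ref{sec:topology}).
\item Approximate this model by an algebraic one (Section~\ref{sec:algebra}).
\item Multiply the coordinates by general positive functions, so that the map to $T$ is birational onto its image and the image has few singular real points (Section~\ref{sec:general}).
\end{enumerate}
Before giving the proofs, we illustrate the first step.

\begin{Example}
For $k=1$, form a graph with vertex set $\F^n$ by drawing $m(\sigma,s)$ edges between the two elements of each coset $s+N(\sigma)$.
Condition \eqref{eq:balance} says that every vertex has even degree, so the edges can be partitioned into closed walks.
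The model has one circle for each walk, and $D$ consists of the midpoints of the edges.
For the plane $x_1+x_2+x_3=1$, there are six squares, one for each crossing point of four lines in $\P^2$, and they glue to $\P^2(\R)$.
When $k\ge3$, gluing cubes along facets need not give a manifold, and we use a bordism instead.
\end{Example}

\subsection{From weights to models}\label{sec:topology}

We use the following theorem of Conner and Floyd \cite[Thm.~17.2]{CF}. Let $g:S\to\Delta$ be a continuous map from a closed smooth manifold to a finite CW complex.
Suppose that $\langle \gamma\cdot g^*a,[S]\rangle=0$ for all $a\in H^*(\Delta;\F)$ and all products $\gamma$ of Stiefel--Whitney classes of $S$, including $\gamma=1$.
Then $g$ extends to a compact smooth manifold with boundary $S$.
When $S$ is a union of spheres, the hypothesis says only that $g_*[S]=0$ in homology modulo two.

\begin{Prop}\label{prop:topology}
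For $m$ and $\Sigma$ as in Theorem~\ref{thm:main}(b), there is a simplicial model $M$ with $m_M=h_M=m$ and $|M|=\Sigma$.
\end{Prop}

\begin{proof}
Subdivide so that $m$ is defined on a unimodular fan $\Phi$, and let $Y$ be the smooth toric variety of $\Phi$.
For $\tau\in\Phi$, the real points of the corresponding orbit have one connected component $O(\tau,s)$ for each coset $s+N(\tau)$.
It lies in the closures of the orthants with sign in this coset.
Let $v_j$ be the primitive generators of the rays and $D_j$ the toric divisors, so that $x_i$ has divisor $\sum_jv_{ji}D_j$.
If $M$ is a closed $k$-manifold and $f:M\to Y(\R)$ is smooth and transverse to all orbits, then pulling back the canonical sections of the $\mathcal O(D_j)$ gives a
simplicial model with $\xi=x\circ f$. In this model,
\begin{equation}\label{eq:pullback}
f(p)\in O(\tau,s)\quad\Longrightarrow\quad \sigma_p=\tau\ \text{ and }\ c_p=s+N(\tau),
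\end{equation}
and all $e_p$ equal $1$.

Let $U\subset Y(\R)$ be the union of the $O(\tau,s)$ such that $\tau$ is a face of some $\sigma$ with $m(\sigma,s)>0$.
Let $U'\subset U$ be the union of those with $\dim\tau<k$. Both sets are open, because a small neighborhood of a point of $O(\tau,s)$
meets only the $O(\tau',s')$ with $\tau'$ a face of $\tau$ and $s'\in s+N(\tau)$.

Let $Q(\tau,s)\subset Y(\R)$ be the closure of
\[
\{x\in(\R^*)^n~|~-\log|x|\in\tau,\ \ \sgn(x)\in s+N(\tau)\}.
\]
If $\dim\tau=j$, the affine chart of $\tau$ is $\R^j\times(\R^*)^{n-j}$. In this chart, $Q(\tau,s)$ is a cube $[-1,1]^j\times\{\varepsilon\}$ with $\varepsilon\in\{\pm1\}^{n-j}$.
It is transverse to the orbits and meets $O(\tau,s)$ only at its center. Its facets are the cubes $Q(\tau',s')$ with $\tau'$ a facet of $\tau$ and $s'\in s+N(\tau)$.
These cubes therefore form a finite cell complex.

For each $k$-dimensional cone $\sigma$ and each coset $s+N(\sigma)$, take $m(\sigma,s)$ closed $k$-balls. Map each ball homeomorphically onto $Q(\sigma,s)$,
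center to center, by a map that is a diffeomorphism near the center. Let $S$ be the disjoint union of the boundary spheres.
We obtain a map $g:S\to\Delta$, where $\Delta\subset U'$ is the union of the boundaries of these cubes.
A $(k-1)$-dimensional cube $Q(\tau,s)$ is covered by $S$ exactly $\sum_{\sigma\supset\tau}m(\sigma,s)$ times. By \eqref{eq:balance}, we have $g_*[S]=0$.
Hence $g$ extends to a map $B\to\Delta$, where $B$ is a compact manifold with boundary $S$.

Gluing the balls to $B$ gives a closed smooth manifold $M_0$ and a continuous map $f:M_0\to U$. It sends every point other than the centers into $U'$.
Keep $f$ fixed near the centers and perturb it elsewhere so that it is smooth and transverse to all orbits. Since $U'$ is open, a small perturbation still sends every other point into $U'$.
By \eqref{eq:pullback}, the resulting model has $m_{M_0}=h_{M_0}=m$ and $|M_0|=|m|$.

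It remains to add the other signed cones $\tau\times\{s\}$ of $\Sigma$. After subdividing, $\tau$ is generated by independent integer vectors $r_1,\dots,r_j$.
On the unit sphere $S^k\subset\R^{k+1}$, take the first $j$ coordinates as $z_1,\dots,z_j$, and put
\begin{equation}\label{eq:sphere}
v_1=2r_1,\ \dots,\ v_j=2r_j,\qquad u_i=(-1)^{s_i}.
\end{equation}
This is a simplicial model with $|S^k|=\tau\times\{s\}$. It has no corners, since $j<k$.
Let $M$ be the disjoint union of $M_0$ and these spheres, where each $z_j$ is extended by $1$ to the other pieces.
\end{proof}

\subsection{From models to algebraic models}\label{sec:algebra}

Benedetti and Tognoli \cite{BT} proved that every closed smooth manifold is diffeomorphic to a nonsingular real algebraic set on which every topological real
vector bundle is isomorphic to an algebraic one. Such a set has a smooth projective complexification, and line bundles extend to it. We use their result in the following form.

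\begin{Thm}[\cite{BT}]\label{thm:BT}
For every closed connected smooth manifold $W$, there is a smooth, geometrically irreducible, projective variety $V$ over $\R$ with $V(\R)$ diffeomorphic to $W$,
such that every topological line bundle on $V(\R)$ comes from an algebraic line bundle on $V$.
\end{Thm}

We also need a standard consequence of Weierstrass approximation.

\begin{Lemma}\label{lem:approx}
Let $L$ be a line bundle on a smooth projective variety $V\subset\P^N$ over $\R$, and let $q$ be the sum of the squares of the homogeneous coordinates.
Every smooth section of $L$ over $V(\R)$ is a $C^1$-limit of sections $a/q^r$ with $a\in H^0(V,L(2r))$ and $r\to\infty$.
\end{Lemma}

\begin{proof}
For some $r_0$, the bundle $L(2r_0)$ is generated by global sections $a_1,\dots,a_h$. A smooth section can be written as $\sum g_ia_i/q^{r_0}$ with smooth functions $g_i$.
The quadratic monomials divided by $q$ embed $V(\R)$ in an affine space, so each $g_i$ is a $C^1$-limit of polynomials in these functions.
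Finally, $r$ can be increased by multiplying $a$ by a power of $q$.
\end{proof}

The transversality condition in Definition~\ref{def:model} is open. So a $C^1$-small perturbation of the $z_j$ and $u_i$ moves the arrangement of zero sets by an isotopy and
preserves the signs of $\xi$ on its complement. It does not change $|M|$, $m_M$, $h_M$, or the property of being simplicial.

\begin{Prop}\label{prop:algebra}
For every nonempty simplicial model $M$, there is a simplicial algebraic model $M'=Z(\R)$, with $Z$ geometrically irreducible, such that
$|M'|=|M|$, $m_{M'}=m_M$, and $h_{M'}=h_M$.
\end{Prop}

\begin{proof}
Since $M$ may be disconnected, we first raise the dimension. Let $W$ be a connected sum of the components of $M\times S^1$, formed along discs disjoint from $M=M\times\{1\}$.
Each $\ell_j$ extends to $M\times S^1$ and is trivial on these discs, so it extends to $W$.
The closed hypersurface $M\subset W$ is the transverse zero set of a section of a line bundle on $W$.

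Write $W=V(\R)$ as in Theorem~\ref{thm:BT}. By Lemma~\ref{lem:approx}, we can approximate this section by $a/q^r$, where $a$ is a general real section of a very ample line bundle.
Let $Z\subset V$ be the zero locus of $a$. Since $\dim V=k+1\ge2$, Bertini's theorem shows that $Z$ is smooth and geometrically irreducible.
Moreover, $Z(\R)$ is isotopic to $M$ in $W$. We transport the model to $Z(\R)$ along this isotopy. Each $\ell_j$ is then isomorphic to the restriction of a line bundle on $W$,
so it comes from an algebraic line bundle on $Z$. Now apply Lemma~\ref{lem:approx} on $Z$ to all of the $z_j$ and $u_i$.
\end{proof}

\subsection{From algebraic models to varieties}\label{sec:general}

The map $\xi$ of an algebraic model need not be birational onto its image, and the closure of the image may have real points that come from non-real points of $Z$.
One perturbation deals with both issues.

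\begin{Prop}\label{prop:general}
Let $M=Z(\R)$ be a nonempty simplicial algebraic model. After the $u_i$ are multiplied by suitable rational functions that are regular and positive on $M$,
it is an algebraic model of a real variety $X$ whose singular real points form a set of dimension at most $2k-n$.
\end{Prop}

\begin{proof}
Embed $Z$ in $\P^N$. Let $A$ be the set of tuples $\alpha=(a_{il},b_l)$ of positive definite quadratic forms, with $1\le i\le n$ and $0\le l\le k$,
for which the $k+1$ hypersurfaces $H_l=\{b_l\,a_{1l}\cdots a_{nl}=0\}$ have no common point on $Z(\C)$. This is a nonempty open semialgebraic set. Put
\[
\xi^\alpha_i\;=\;\xi_i\prod_{l=0}^k\frac{a_{il}}{b_l},
\]
and let $\Gamma_\alpha\subset Z(\C)\times T(\C)$ be the closure of the graph of $\xi^\alpha$.
The projection $\Gamma_\alpha\to T(\C)$ is proper, so its image is the set of complex points of an irreducible closed subvariety $X$ defined over $\R$.

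Near a real point $p\notin D$, the map $\xi^\alpha$ is regular, so $\Gamma_\alpha$ is locally isomorphic to $Z$.
Over a point $p\in D$, the set $\Gamma_\alpha$ is empty. Indeed, the model is simplicial, so there is $c\in\Z^n$ with $c\cdot v_j>0$ for all $j\in J(p)$.
The monomial $(\xi^\alpha)^c$ is then regular at $p$ and vanishes there, so $\xi^\alpha$ has no limit in $T(\C)$ at $p$.

We claim that, for general $\alpha\in A$, each of the following semialgebraic sets has real dimension at most $2k-n$:
\begin{enumerate}
\item[($E_1$)] the points $(p,y)\in\Gamma_\alpha$ with $y$ real and $p$ not real;
\item[($E_2$)] the pairs of distinct points of $M\setminus D$ with the same image under $\xi^\alpha$;
\item[($E_3$)] the tangent lines of $M\setminus D$ on which $d\xi^\alpha$ vanishes.
\end{enumerate}
It suffices to show that each total space over $A$ has dimension at most $\dim A+2k-n$.

For $E_1$, we may restrict to the points with $p\notin H_l$ for a fixed $l$. Fix all parameters except $a_{1l},\dots,a_{nl}$, and let $\Gamma'$ be the closure of the graph of the map
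with the $l^{\rm th}$ factors omitted. It has real dimension $2k$. Away from $H_l$, the points of $\Gamma_\alpha$ are given by
$y_i=y'_i\cdot(a_{il}/b_l)(p)$ with $(p,y')\in\Gamma'$. Since $p$ is not real, the map $a\mapsto(a/b_l)(p)$ from real quadratic forms to $\C$ is surjective.
So, for each $(p,y')$, the reality of $y$ imposes one nontrivial linear condition on each of the $n$ forms $a_{il}$. This gives the required bound.

For $E_2$ and $E_3$, fix all parameters except $a_{10},\dots,a_{n0}$. Quadratic forms separate points and tangent vectors.
So each pair of distinct points, and each tangent line, again imposes one nontrivial linear condition on each $a_{i0}$.
The pairs form a set of dimension $2k$ and the tangent lines a set of dimension $2k-1$. This proves the claim.

Fix a general $\alpha$, and let $E\subset X(\R)$ be the union of the images of $E_1$, $E_2$, and $E_3$. Then $\dim E\le 2k-n<k$.
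The bound on $E_3$ shows that $\xi^\alpha$ is an immersion at some real point. Hence $X$ and $X(\R)$ have dimension $k$, and $X(\R)\neq E$.
A point $y\in X(\R)\setminus E$ has exactly one preimage in $\Gamma_\alpha$. This preimage lies over $M\setminus D$, and $\xi^\alpha$ is an immersion there.
A proper surjective morphism of complex varieties whose fiber over $y$ is a single reduced point is an isomorphism over a neighborhood of $y$.
Thus $\xi^\alpha$ is birational onto $X$, and $X$ is nonsingular at every real point outside $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Apply Propositions~\ref{prop:topology}, \ref{prop:algebra}, and \ref{prop:general} in turn. Positive factors in the $u_i$ do not change $|M|$, $m_M$, or $h_M$.
So Proposition~\ref{prop:model} gives $m_X=h_X=m$ and $\sTrop(X_\reg(\R))=\Sigma$. The variety $X$ is geometrically irreducible because $Z$ is.
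The last assertion of the theorem follows by applying Theorem~\ref{thm:Ale} to the singular real points.
\end{proof}

\section{Positive parts, supports, and families}\label{sec:variants}

\subsection{Positive tropical varieties}

Many applications involve only the positive orthant, e.g., \cite{SW,RT}. The natural weight of a cone is then its number of positive sheets,
and the characterization involves neither signs nor lattices.

\begin{Thm}\label{thm:positive}
Let $1\le k<n$, and let $h$ assign a nonnegative integer to each $k$-dimensional cone of a rational fan $\Phi$ in $\R^n$.
There is a real variety $X$ with $h_X(\cdot,0)=h$ if and only if $\sum_{\sigma\supset\tau}h(\sigma)$ is even for every $(k-1)$-dimensional cone $\tau\in\Phi$.
In this case, $\Trop_+(X_\reg(\R))$ can be any nonempty set obtained from the support of $h$ by adding finitely many rational cones of dimension less than $k$.
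If $n>2k$, the same holds for $\Trop_+(X(\R))$.
\end{Thm}

\begin{proof}
Necessity was shown in the proof of Theorem~\ref{thm:main}(a). For the converse, by Theorem~\ref{thm:main}(b) it suffices to find a real weight $m$,
balanced modulo two, with $m(\cdot,0)=h$.

We may assume that $\Phi$ is complete and unimodular. It triangulates $S^{n-1}$, and $h$ is a reduced $(k-1)$-cycle modulo two on this sphere.
Since $k<n$, it is the boundary of a sum of $(k+1)$-dimensional cones $\rho$. For such a cone with primitive generators $v_0,\dots,v_k$,
let $X_\rho$ be the image of the hyperplane $z_0+\dots+z_k=1$ under the embedding of tori $x_i=\prod_jz_j^{v_{ji}}$.
It has the algebraic model $\P^k(\R)$ with $k+2$ hyperplanes. The corners of sign $0$ are the vertices of the simplex on which all $z_j$ are positive.
So $h_{X_\rho}(\cdot,0)$ equals $1$ on the facets of $\rho$ and $0$ elsewhere.

By Theorem~\ref{thm:main}(a), the real weight $m'=\sum_\rho m_{X_\rho}$ is balanced modulo two. By \eqref{eq:parity}, we have $m'(\cdot,0)\equiv h$ modulo two.
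On a fan that carries both $m'$ and $h$, set $m(\sigma,s)=h(\sigma)$ for $s\in N(\sigma)$ and $m(\sigma,s)=m'(\sigma,s)$ otherwise.
Then $m\equiv m'$ modulo two, so $m$ is as required.
\end{proof}

\subsection{Fans without weights}

If multiplicities are ignored, then Theorem~\ref{thm:Ale} is all that can be said. Part (b) below concerns all real points and holds in every codimension.

\begin{Thm}\label{thm:support}
Let $1\le k<n$.
\begin{enumerate}
\item[(a)] Every nonempty signed fan of dimension at most $k$ equals $\sTrop(X_\reg(\R))$ for some real variety $X$, which has no singular real points if $n>2k$.
\item[(b)] Every nonempty finite union $\Sigma\subset\R^n$ of rational cones of dimension at most $k$ equals $\Trop_\R(X(\R))$ for some smooth real variety $X$.
\end{enumerate}
\end{Thm}

\begin{proof}
The model \eqref{eq:sphere} also makes sense for $j=k$. For (a), apply Propositions~\ref{prop:algebra}, \ref{prop:general}, and \ref{prop:model} to a disjoint union of such spheres.

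For (b), let $Y$ be a smooth projective toric variety whose fan has a subfan with support $\Sigma$. For each cone $\tau$ of the subfan, choose a point of $O(\tau,0)$.
Around these points choose disjoint smooth coordinate balls, in which the toric boundary is $y_1\cdots y_j=0$ with $j=\dim\tau\le k$.
Let $g_1$ be a smooth function on $Y(\R)$ that equals $|y|^2-\varepsilon$ where $|y|^2\le2\varepsilon$ in each ball, and is positive elsewhere.
For $2\le i\le n-k$, let $g_i$ be a smooth function that equals $y_{k+i}$ on the same sets.
The functions $g_1,\dots,g_{n-k}$ transversely cut out one $k$-sphere in each ball. This sphere is transverse to the orbits and meets exactly the orbits of the faces of $\tau$.

By Lemma~\ref{lem:approx} and Bertini's theorem, a small perturbation of this union of spheres is $Z(\R)$ for a smooth, geometrically irreducible complete intersection $Z\subset Y$.
The inclusion of $Z(\R)$ in $Y(\R)$ gives an algebraic model of $X=Z\cap T$. Now apply \eqref{eq:pullback} and Proposition~\ref{prop:model}.
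\end{proof}

\subsection{Non-constant coefficients}

Definition~\ref{def:weight} applies equally to a finite complex of polyhedra defined by rational inequalities,
with $N(\sigma)$ taken from the linear space parallel to $\sigma$.

\begin{Cor}\label{cor:family}
Let $m\neq0$ be a real weight of dimension $k$ on such a complex in $\R^n$, balanced modulo two.
There is a $k$-dimensional subvariety $X_t$ of the torus over $K$, not necessarily irreducible, such that the signed tropicalization of $X_t(K)$ contains $|m|$
and agrees with it outside a polyhedral set of dimension at most $2k-n$.
For general rational $w\in\sigma$, the number of points of $X_t(K)$ described in Proposition~\ref{prop:count} is $m(\sigma,s)$.
\end{Cor}

\begin{proof}
Replacing $t$ by a positive rational power rescales tropicalizations, so we may assume that every cell contains a point of $2\Z^n$.
In $\R\times\R^n$, give the closed cones over $\{1\}\times\sigma$ and over $\{-1\}\times\sigma$ the weight $m(\sigma,s)$ at both signs $(0,s)$ and $(1,s)$.
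The lattices of these cones reduce to $\F\times N(\sigma)$, so after subdivision this is a real weight of dimension $k+1$.
It satisfies \eqref{eq:balance} by hypothesis away from the hyperplane $w_0=0$, and by mirror symmetry along that hyperplane.
Realize it by $X$ as in Theorem~\ref{thm:main}(b), adding no cones, and let $X_t$ be the fiber $x_0=t$.

The signed tropicalization of $X_t(K)$ lies in the slice of $\sTrop(X(\R))$ at $w_0=1$.
The singular real points of $X$ contribute cones of dimension at most $2(k+1)-(n+1)$, whose slices have dimension at most $2k-n$.
Proposition~\ref{prop:count}, with $0\in I$, gives the count of points. This count also shows that all of $|m|$ occurs.
\end{proof}

\section{Examples from matroids}\label{sec:examples}

The {\bf total real multiplicity} of $X$ at a point $w$ of rank $k$ is the sum of $e(\nu)$ over all real branches at $w$.
We say that $X$ {\bf realizes} a pure $k$-dimensional rational fan $\Phi$ {\bf with real multiplicity one} if this number is $1$ on $\Phi$ and $0$ elsewhere.
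This notion does not mention signs.

A {\bf real phase structure} on $\Phi$ \cite[Def.~2.2]{RRS} assigns one coset of $N(\sigma)$ to each maximal cone $\sigma$, in such a way that
the cosets around any cone of codimension one cover each element of $\F^n$ an even number of times.
This is the same as a real weight, balanced modulo two, that on each maximal cone equals $1$ on one coset and $0$ on the others.
Theorem~\ref{thm:main} therefore shows that $\Phi$ can be realized with real multiplicity one if and only if it has a real phase structure, and that every real phase structure occurs.

By \cite[Thm.~1.1 and \S2.3]{RRS}, the real phase structures on the Bergman fan of a loopless matroid, in either its affine or its projective form,
correspond bijectively to the orientations of the matroid. We obtain an algebraic counterpart of the topological representation theorem of Folkman and Lawrence \cite{FL}.

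\begin{Thm}\label{thm:matroid}
Let $\mathcal M$ be a loopless matroid of rank $k+1$ on $n+1$ elements, where $1\le k<n$, and let $\Phi\subset\R^n$ be its projective Bergman fan.
Then $\mathcal M$ is orientable if and only if some real variety $X$ realizes $\Phi$ with real multiplicity one.
Every orientation of $\mathcal M$ arises from such an $X$ with $\Trop_\R(X_\reg(\R))=\Phi$, and with $X(\R)=X_\reg(\R)$ if $n>2k$.
\end{Thm}

\begin{Example}
The V\'amos matroid has rank $4$ on $8$ elements, so $k=3$ and $n=7>2k$. It is orientable \cite{BLV}, although it is not algebraic over any field \cite{IM}.
Hence there is an irreducible threefold $X$ in the $7$-dimensional torus, with no singular real points, whose real tropical variety is exactly the Bergman fan of the V\'amos matroid.
\end{Example}

\begin{Example}
The Fano matroid is not orientable \cite{BLV}. By Theorem~\ref{thm:support}(b), its Bergman fan is nevertheless the real tropical variety of a smooth surface.
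By Theorem~\ref{thm:matroid}, no such surface has real multiplicity one.
More generally, orientability of matroids of rank three is NP-complete \cite{RG}. So it is NP-hard to decide whether a two-dimensional fan can be realized with real multiplicity one.
Once the signs are given, realizability is decided by the parity check~\eqref{eq:balance}.
\end{Example}

\section{Conclusion}

Balancing modulo two is a complete description of the multiplicities of real and positive tropical varieties.
For the computations with surfaces proposed in \cite{BHV}, it gives a consistency check on the top-dimensional cones,
and Theorem~\ref{thm:main} shows that no further check of this kind is valid for all inputs.

Two questions remain open. When $n\le2k$, our construction allows singular real points that may add cones of dimension up to $2k-n$,
and we do not know whether these cones can always be avoided while keeping the prescribed multiplicities.
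The construction also gives no bound on the degree of $X$. It would be interesting to find the least degree of a threefold that realizes the V\'amos matroid.

\end{document}
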